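\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,dsfont}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathds R}
\newcommand{\Z}{\mathds Z}
\newcommand{\Pp}{\mathds P}
\newcommand{\Ee}{\mathds E}
\newcommand{\I}{\mathds 1}
\newcommand{\E}{\mathscr E}
\newcommand{\F}{\mathscr F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Eigenvalues of Time-Changed Dirichlet Forms]{\bfseries Two-Sided Estimates for All Eigenvalues of Time-Changed Dirichlet Forms and Weighted Fractional Laplacians}
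\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n$-th eigenvalue of any symmetric Dirichlet form is determined, up to a factor $C\log(n+1)$, by the capacities and masses of exactly $n$ disjoint condensers. The logarithm is optimal. For reversible Markov chains this gives the higher order Cheeger inequality $h_n\le C\sqrt{\lambda_n\log(n+1)}$, with the same index on both sides. For the operator $-W(x)(-\Delta)^{\alpha/2}$ on $\R^d$, with any $d\ge1$ and $\alpha\in(0,2]$, we remove the logarithm and obtain constants that depend neither on $n$ nor on $W$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the size of the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $-L$, where
\begin{equation}\label{e:L}
L=-W(x)(-\Delta)^{\alpha/2}
\end{equation}
acts on $L^2(\R^d;\mu)$ with $\mu(dx)=W(x)^{-1}\,dx$, and about the same question for an arbitrary symmetric Markov generator. For $W(x)=(1+|x|)^\beta$ and $d>\alpha$, J.~Wang \cite{W} showed that the spectrum is discrete exactly when $\beta>\alpha$, and that $\lambda_n$ is then of order $n^{\alpha/d}$. The constants there depend on the weight, and the case $d\le\alpha$ was left open. We look for one formula that gives the order of every eigenvalue for every weight.

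Let $\Cp(A,\Omega)$ be the infimum of the energies of functions that are at least $1$ on $A$ and vanish outside $\Omega$, and set
\begin{equation}\label{e:kappa}
\kappa_n=\inf\Big\{\max_{1\le i\le n}\frac{\Cp(A_i,\Omega_i)}{\mu(A_i)}:\ A_i\subset\Omega_i,\ \ \Omega_1,\dots,\Omega_n\text{ disjoint}\Big\},
\end{equation}
where $0<\mu(A_i)<\infty$. We show that for \emph{every} symmetric Dirichlet form and all $n\ge1$,
\begin{equation}\label{e:I1}
\frac{c\,\kappa_n}{\log(n+1)}\le\lambda_n\le2\kappa_n
\end{equation}
with an absolute constant $c>0$; see Theorem \ref{T:gen}. In this generality the logarithm cannot be improved. For the operator \eqref{e:L}, with any $d\ge1$ and $\alpha\in(0,2]$, we show that
\begin{equation}\label{e:I2}
c(d,\alpha)\,\kappa_n\le\lambda_n\le2\kappa_n ;
\end{equation}
see Theorem \ref{T:frac}. No growth or regularity of $W$ is assumed, and $\mu$ may be any Radon measure. When $d=1<\alpha<2$, this becomes the explicit formula
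$$\frac1{\lambda_n}\asymp\sup\Big\{\min_{1\le i\le n}|I_i|^{\alpha-1}\mu(I_i):\ I_1,\dots,I_n\text{ intervals with disjoint doubles}\Big\}.$$

For $n=1$, \eqref{e:I1} is Maz'ya's isocapacitary criterion \cite{Maz}. Miclo \cite{M08} conjectured that $\lambda_n$ is comparable, with constants depending only on $n$, to the best Rayleigh quotient achievable simultaneously by $n$ disjointly supported functions. Lee, Oveis Gharan and Trevisan \cite{LOT} proved this for graphs, with a loss polynomial in $n$. Their theorem was carried over to general Markov operators in \cite{M15,FYW}. In terms of the $n$-way Cheeger constant $h_n$ of a graph, the bounds of \cite{LOT} are
$$h_n\le Cn^2\sqrt{\lambda_n}\qquad\text{and}\qquad h_n\le C\sqrt{\lambda_{2n}\log(n+1)}.$$
A bound of the second type was found independently by Louis, Raghavendra, Tetali and Vempala \cite{LRTV}. Since $\lambda_{n+1}/\lambda_n$ can be arbitrarily large, the shift of the index is a real loss, and these works left open whether a polylogarithmic factor is possible without it. From \eqref{e:I1} we get
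\begin{equation}\label{e:I3}
h_n\le C\sqrt{\lambda_n\log(n+1)},
\end{equation}
which has the optimal order by the examples in \cite{LOT,LRTV}. On $\R^d$, eigenvalues for general weights have been counted by cubes or condensers in the work of Fefferman and Phong \cite{Fe}, Kerman and Sawyer \cite{KS}, and Grigor'yan, Netrusov and Yau \cite{GNY}. Those counts lose a constant factor in the index, whereas \eqref{e:I2} does not. To our knowledge \eqref{e:I1}--\eqref{e:I3} are new, although we cannot rule out very recent preprints on these questions.

In probabilistic terms, $L$ generates the symmetric $\alpha$-stable process run with the clock whose Revuz measure is $\mu$; see \cite[Chapter 5]{CF}. Such a time change leaves capacities unchanged and affects only the denominators in \eqref{e:kappa}. Thus \eqref{e:I2} describes the spectra of all time changes of the stable process at once, both in the transient and in the recurrent case. In the recurrent case, criteria for a spectral gap were obtained in \cite{CW,TW}; they concern $n=2$.

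The proof of \eqref{e:I1} uses the angular distance of a spectral embedding and its spreading property from \cite{LOT}, and a Gaussian rounding in the spirit of \cite{CMM,LRTV}. The new step is a dichotomy. Either the rounding produces all the missing functions at once, or one function can be split off at the cost of exactly one dimension and a small perturbation of the remaining ones. To prevent these perturbations from accumulating in one direction, we change the embedding at each step by the matrix multiplicative weights rule \cite{AW,AK}. The proof of \eqref{e:I2} is different: it selects balls greedily in order of increasing radius and imposes one linear condition for each ball.

Section \ref{S:gen} deals with general Dirichlet forms and proves \eqref{e:I1} and \eqref{e:I3}. Section \ref{S:frac} deals with weighted fractional Laplacians. The Appendix collects the standard tools that are used.

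\section{Eigenvalue estimates for general Dirichlet forms}\label{S:gen}

\subsection{A dichotomy for subspaces of low energy}
Let $\mu$ be a $\sigma$-finite Borel measure on a Polish space $X$, and let $(\E,\F)$ be a symmetric Dirichlet form on the real space $L^2(\mu)$. Write $\|f\|$ for the $L^2(\mu)$-norm, $\E(f)=\E(f,f)$ and $\E_\ell(f)=\E(f)+\ell\|f\|^2$. For a vector-valued function $f$, the quantities $\|f\|^2$, $\E(f)$ and $\E_\ell(f)$ are summed over the components. We fix Borel versions of all functions, and call functions \emph{disjoint} if at each point at most one of them is non-zero. Throughout the paper,
$$\varphi(s)=1\wedge(1-s)_+,\qquad s\in\R.$$

\begin{proposition}\label{P:dich}
Let $E\subset\F$ be a subspace of dimension $j\ge1$, let $\ell\ge4096(1+\log j)$, and let $\chi:X\to[0,1]$ be measurable. Assume that for all $u\in E$ we have $\chi u\in\F$ and
\begin{equation}\label{e:hyp}
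\E(u)\le\|u\|^2,\qquad\|\chi u\|^2\ge\tfrac12\|u\|^2,\qquad\E(\chi u)\le\ell\|u\|^2 .
\end{equation}
Call $f\in\F\setminus\{0\}$ \emph{admissible} if $f=0$ on $\{\chi=0\}$ and $\E(f)\le C_0\ell\|f\|^2$, where $C_0=2\cdot10^9$. Let $P$ be a non-negative symmetric operator on $E$ with $\tr P=1$. Then at least one of the following statements holds.
\begin{itemize}
\item[(i)] There are an admissible function $f$, a measurable function $\zeta:X\to[0,1]$ with $\zeta=1$ on $\{f\ne0\}$, a subspace $E'\subset E$ of dimension $j-1$, and a non-negative symmetric operator $B$ on $E$ such that
$$\zeta u\in\F\quad\text{and}\quad\E_\ell(\zeta u)=\langle Bu,u\rangle\qquad\text{for }u\in E',$$
and
\begin{equation}\label{e:B}
\tr B+j\tr(PB)\le C_1:=1200.
\end{equation}
\item[(ii)] There are $j$ disjoint admissible functions.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U=(u_1,\dots,u_j)$ be an orthonormal basis of $E$, and identify $\xi\in\R^j$ with $\xi\cdot U\in E$. Set
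$$S=(I+jP)^{1/2},\qquad Y=SU,\qquad h=\chi|Y|,$$
and $\Phi=Y/|Y|$ on $\{Y\ne0\}$. Then $|Y|\ge|U|$. The components of $Y$ belong to $E$, so \eqref{e:hyp} and Lemma \ref{L:contr} give
\begin{equation}\label{e:Y}
\|Y\|^2=\tr S^2=2j,\qquad\E(Y)\le2j,\qquad\E(h)\le\E(\chi Y)\le2j\ell .
\end{equation}
All functions defined below in terms of $\Phi$ are set equal to $0$ on $\{Y=0\}$.

Let $G=\{0<|Y|\le4|U|\}$ and $d\nu=\chi^2|U|^2\I_G\,d\mu$. Since $|U|^2\le|Y|^2/16$ outside $G$,
\begin{equation}\label{e:nu}
\frac{3j}8\le\nu(G)\le j,\qquad d\nu\le h^2\,d\mu .
\end{equation}
For $x\in G$ and $r>0$, put $N(x,r)=\{y\in G:|\Phi(y)-\Phi(x)|\le r\}$. We claim that
\begin{equation}\label{e:spread}
\nu\big(N(x,1/8)\big)\le4/3,\qquad x\in G.
\end{equation}
Indeed, let $e=U(x)/|U(x)|$ and $y\in N(x,1/8)$. The vector $S^{-1}\Phi(y)=U(y)/|Y(y)|$ has length at least $1/4$. Since $S\ge I$, it lies within distance $1/8$ of $S^{-1}\Phi(x)\in\R e$. Hence $(e\cdot U(y))^2\ge\frac34|U(y)|^2$, and \eqref{e:spread} follows from $\|e\cdot U\|=1$.

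Now set
$$\eps=\ell^{-1/2}\le\tfrac1{64},\qquad\delta=10^{-6},\qquad H=\{x\in G:\nu(N(x,\eps))\ge\delta\}.$$

(1) \emph{If $\nu(H)\ge j/8$, then {\rm(i)} holds.} Choose a maximal family $x_1,\dots,x_m\in H$ such that the unit vectors $\omega_a=\Phi(x_a)$ have mutual distances greater than $8\eps$. The sets $N(x_a,1/8)$ cover $H$, so $m\ge3j/32\ge j/11$ by \eqref{e:spread}. Let $\Pi_a$ be the orthogonal projection of $\R^j$ onto $\omega_a^\perp$, and define
\begin{align*}
F_a&=|Y|\,\varphi\big(\eps^{-1}|\Phi-\omega_a|-1\big),& f_a&=F_a\wedge h,\\
\zeta_a&=\varphi\big(\eps^{-1}|\Phi-\omega_a|-2\big),& R_a&=\zeta_a\,\Pi_aY .
\end{align*}
Then $f_a=0$ on $\{\chi=0\}$, and $\zeta_a=1$ on $\{f_a\ne0\}$. Moreover $f_a=h$ on $N(x_a,\eps)$, so $\|f_a\|^2\ge\delta$ by \eqref{e:nu}.

On the unit sphere, the functions $\omega\mapsto\varphi(\eps^{-1}|\omega-\omega_a|-1)$ are disjoint and $\eps^{-1}$-Lipschitz. Together they form a vector-valued map that is bounded by $1$ and $\sqrt2\eps^{-1}$-Lipschitz. By Corollary \ref{C:contr}(i), (ii) and \eqref{e:Y},
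$$\sum_a\E(f_a)\le(1+\sqrt{2\ell})^2\,\E(Y)+2\E(h)\le12j\ell .$$
Next, $|\Pi_a\omega|\le|\omega-\omega_a|$. Therefore the map $\omega\mapsto\varphi(\eps^{-1}|\omega-\omega_a|-2)\Pi_a\omega$ is bounded by $3\eps$ and is $4$-Lipschitz. These maps are also disjoint, so Corollary \ref{C:contr}(i) yields
$$\sum_a\E_\ell(R_a)\le(3\eps+4\sqrt2)^2\,\E(Y)+9\eps^2\ell\,\|Y\|^2\le90j .$$
Consequently there is an index $a$ with
$$\ell^{-1}\E(f_a)+\E_\ell(R_a)\le102j/m\le C_1 .$$
For this index, $f=f_a$ is admissible. Take $\zeta=\zeta_a$ and $E'=\{\xi:S^{-1}\xi\perp\omega_a\}$, and define $B$ by
$$\langle B\xi,\xi\rangle=\E_\ell\big((S^{-1}\xi)\cdot R_a\big),\qquad\xi\in\R^j .$$
For $\xi\in E'$ we have $(S^{-1}\xi)\cdot R_a=\zeta\,(S^{-1}\xi)\cdot Y=\zeta\,(\xi\cdot U)$. Finally,
$$\tr B+j\tr(PB)=\tr(SBS)=\E_\ell(R_a)\le C_1 .$$

(2) \emph{If $\nu(H)<j/8$, then {\rm(ii)} holds.} Let $\nu'$ be the restriction of $\nu$ to $G\setminus H$. By \eqref{e:nu}, its total mass $M$ is at least $j/4$. Let $t=\sqrt{8\ell\log(1/\delta)}$, take $q$ and $\psi$ from Lemma \ref{L:gauss}, and let $m=\lfloor1/q\rfloor$, so that $\frac12\le mq\le1$. Let $g_1,\dots,g_m$ be independent standard Gaussian vectors in $\R^j$, and define
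$$Z_a=\psi(g_a\cdot\Phi),\qquad F_a=|Y|\Big(Z_a-\max_{b\ne a}Z_b\Big)_+,\qquad f_a=F_a\wedge h .$$
The functions $f_a$ are disjoint and vanish on $\{\chi=0\}$.

We first bound their energy. When $z\in\R^m$ is replaced by $z'$, at most two of the numbers $(z_a-\max_{b\ne a}z_b)_+$ change, and each changes by at most $2|z-z'|$. By Lemma \ref{L:gauss}(iii) and $mq\le1$, Corollary \ref{C:contr}(i) applies to $(F_a)$ with $b_0=1$ and $b_1=\sqrt8\,t$. Together with Corollary \ref{C:contr}(ii) and $t^2\ge8\ell$, this gives
\begin{equation}\label{e:en}
\Ee\sum_a\E(f_a)\le(1+\sqrt8\,t)^2\cdot2j+4j\ell\le19t^2j\le76t^2M .
\end{equation}

We next bound their mass. Put
$$w_a=\nu'\big(\{Z_a=1\text{ and }Z_b=0\text{ for all }b\ne a\}\big).$$
On the set in question $f_a=h$, so $\|f_a\|^2\ge w_a$. By Lemma \ref{L:gauss}(i) and independence,
\begin{equation}\label{e:m1}
\Ee\sum_aw_a\ge\frac{mq}{18}(1-q)^{m-1}M\ge\frac M{36e}\ge\frac M{100}.
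\end{equation}
By Lemma \ref{L:gauss}(ii) and the choice of $t$,
$$\Ee\sum_aw_a^2\le\iint\delta^{\,\ell|\Phi(x)-\Phi(y)|^2}\,\nu'(dy)\,\nu'(dx).$$
Fix $x\in G\setminus H$ and split the inner integral into three parts. The set $N(x,\eps)$ contributes at most $\delta$, because $x\notin H$. The set $N(x,1/8)\setminus N(x,\eps)$ contributes at most $4\delta/3$, by \eqref{e:spread}. The rest contributes at most $j\delta^{\ell/64}\le\delta$. Thus
\begin{equation}\label{e:m2}
\Ee\sum_aw_a^2\le4\delta M .
\end{equation}

Let $K=15200\,t^2$, and let $\mathcal N$ be the number of indices $a$ with $\E(f_a)<Kw_a$. Since $K\le C_0\ell$, each such $f_a$ is admissible. For $\tau=800$, the quantity
$$2\tau\big(w_a-K^{-1}\E(f_a)\big)-\tau^2w_a^2$$
never exceeds $1$, and it is non-positive for the indices not counted by $\mathcal N$. Summing over $a$ and using \eqref{e:en}--\eqref{e:m2}, we obtain
$$\Ee\,\mathcal N\ge2\tau\Big(\frac1{100}-\frac1{200}\Big)M-4\delta\tau^2M=(8-2.56)M\ge j .$$
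Hence $\mathcal N\ge j$ for some realization of $g_1,\dots,g_m$.
\end{proof}

\subsection{Isocapacitary and Cheeger inequalities of higher order}
Define
\begin{align*}
\lambda_n&=\inf_{E\subset\F,\ \dim E=n}\ \sup_{u\in E\setminus\{0\}}\frac{\E(u)}{\|u\|^2},\\
\Lambda_n&=\inf\Big\{\max_{1\le i\le n}\frac{\E(f_i)}{\|f_i\|^2}:\ f_1,\dots,f_n\in\F\setminus\{0\}\text{ disjoint}\Big\},
\end{align*}
with $\inf\emptyset=\infty$. By the min-max principle, $\lambda_n$ is the $n$-th eigenvalue below the essential spectrum if there is one, and the bottom of the essential spectrum otherwise. The constant $\kappa_n$ is given by \eqref{e:kappa}, with test functions in $\F$. It is comparable to $\Lambda_n$ by Maz'ya's truncation argument.

\begin{lemma}\label{L:easy}
For all $n\ge1$, we have $\frac12\lambda_n\le\Lambda_n\le\kappa_n\le16\Lambda_n$.
\end{lemma}

\begin{proof}
Disjoint functions are orthogonal, so the first inequality follows from Corollary \ref{C:contr}(iv). The second holds because a test function for $\Cp(A,\Omega)$ has squared norm at least $\mu(A)$.

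For the third, let $f\in\F\setminus\{0\}$ and $\Omega=\{f\ne0\}$. For $k\in\Z$, put $A_k=\{|f|\ge2^{k+1}\}$ and $f_k=(|f|-2^k)_+\wedge2^k$. By Lemma \ref{L:contr},
$$\sum_k4^k\Cp(A_k,\Omega)\le\sum_k\E(f_k)\le\E(f),\qquad\text{while}\qquad\sum_k4^k\mu(A_k)\ge\frac{\|f\|^2}{16}.$$
So $\Cp(A_k,\Omega)/\mu(A_k)\le16\E(f)/\|f\|^2$ for some $k$ with $\mu(A_k)>0$. Apply this to each of $f_1,\dots,f_n$.
\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{T:gen}
There is an absolute constant $C$ such that for every symmetric Dirichlet form and all $n\ge1$,
$$\tfrac12\lambda_n\le\Lambda_n\le C\log(n+1)\,\lambda_n .$$
In particular, \eqref{e:I1} holds.
\end{theorem}

\begin{proof}
By Lemma \ref{L:easy}, only the upper bound for $\Lambda_n$ remains. Let $\lambda_n<\lambda<\infty$. Replacing $\E$ by $\E/\lambda$, we may assume that there is an $n$-dimensional subspace $E_n\subset\F$ on which $\E(u)\le\|u\|^2$. Set $\ell=50C_1\log(n+1)$. It suffices to find $n$ disjoint non-zero functions whose Rayleigh quotients are at most $C_0\ell$.

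We proceed by downward induction on $j=n,\dots,1$. At stage $j$ we have a subspace $E_j\subset E_n$ of dimension $j$, and functions $f_r,\zeta_r$ for $j<r\le n$, with the following properties.
\begin{itemize}
\item[(a)] The $f_r$ are non-zero and disjoint, and $\E(f_r)\le C_0\ell\|f_r\|^2$.
\item[(b)] $0\le\zeta_r\le1$, $\zeta_r=1$ on $\{f_r\ne0\}$, and $\zeta_ru\in\F$ for $u\in E_j$.
\item[(c)] The symmetric operator $T_j$ on $E_j$ given by $\langle T_ju,u\rangle=C_1^{-1}\sum_{r>j}\E_\ell(\zeta_ru)$ satisfies
$$\tr e^{T_j}\le n\prod_{r=j+1}^n\Big(1+\frac2r\Big).$$
\end{itemize}
These hold for $j=n$, with $T_n=0$.

Suppose that they hold for some $j\ge1$. Since $\prod_{r=2}^n(1+2/r)=(n+1)(n+2)/6\le n^2$, property (c) gives $T_j\le(3\log n)I$. Hence
$$\sum_{r>j}\big(\E(\zeta_ru)+\ell\|\zeta_ru\|^2\big)\le\frac\ell{16}\|u\|^2,\qquad u\in E_j .$$
Let $\chi=1-\max_{r>j}\zeta_r$, with $\chi=1$ if $j=n$. For $u\in E_j$ we get $\|(1-\chi)u\|\le\|u\|/4$. By Corollary \ref{C:contr}(iii), we also get $(1-\chi)u\in\F$ and $\E((1-\chi)u)\le\ell\|u\|^2/8$. Therefore \eqref{e:hyp} holds on $E_j$. Apply Proposition \ref{P:dich} with
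$$P=\frac{e^{T_j}}{\tr e^{T_j}} .$$
By (b), every admissible function is disjoint from all $f_r$ with $r>j$. So in case (ii) we have $j+(n-j)$ functions of the required kind, and we stop.

In case (i), put $f_j=f$, $\zeta_j=\zeta$ and $E_{j-1}=E'$. If $j=1$, we again have $n$ functions. Otherwise (a) and (b) hold at stage $j-1$, and $T_{j-1}$ is the compression to $E_{j-1}$ of $T_j+B'$, where $B'=B/C_1$. By \eqref{e:B}, we have $0\le B'\le I$ and $\tr(PB')\le1/j$. In particular $e^{B'}\le I+2B'$. The trace inequalities \eqref{e:GT} now give
$$\tr e^{T_{j-1}}\le\tr e^{T_j+B'}\le\tr\big(e^{T_j}e^{B'}\big)\le\big(1+2\tr(PB')\big)\tr e^{T_j}\le\Big(1+\frac2j\Big)\tr e^{T_j}.$$
This is (c) at stage $j-1$, which completes the induction.
\end{proof}

Let $p(x,dy)$ be a Markov kernel that is reversible with respect to $\mu$, and consider
$$\E(f)=\frac12\iint(f(x)-f(y))^2\,p(x,dy)\,\mu(dx).$$
For the random walk on a finite weighted graph, the $\lambda_n$ are the eigenvalues of the normalized Laplacian. The $n$-way Cheeger constant is
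$$h_n=\inf\ \max_{1\le i\le n}\frac1{\mu(A_i)}\int_{A_i}p(x,A_i^c)\,\mu(dx),$$
where the infimum runs over disjoint sets $A_1,\dots,A_n$ of finite positive measure.

\begin{corollary}\label{C:cheeger}
There is an absolute constant $C$ such that for every reversible Markov kernel and all $n\ge1$,
$$\tfrac12\lambda_n\le h_n\le C\sqrt{\lambda_n\log(n+1)} .$$
\end{corollary}

\begin{proof}
The quotient in the definition of $h_n$ is $\E(\I_{A_i})/\|\I_{A_i}\|^2$, so $h_n\ge\Lambda_n$. For $f\in L^2(\mu)\setminus\{0\}$, the Cauchy--Schwarz inequality gives
$$\int_0^\infty\E(\I_{\{f^2>s\}})\,ds=\frac12\iint|f(x)^2-f(y)^2|\,p(x,dy)\,\mu(dx)\le\sqrt{2\E(f)}\,\|f\|,$$
while $\int_0^\infty\mu(f^2>s)\,ds=\|f\|^2$. Choosing a suitable level set of each of $n$ disjoint functions, we get $h_n\le\sqrt{2\Lambda_n}$. Now apply Theorem \ref{T:gen}.
\end{proof}

\begin{remark}
A well-known example shows that the logarithm in Theorem \ref{T:gen} is needed. Let $\mu$ be the standard Gaussian measure on $\R^{n-1}$, $n\ge2$, and let $\E(f)=\int|\nabla f|^2\,d\mu$. Then $\lambda_n=1$. Among $n$ disjoint functions of norm one, some $f$ has $\mu(f\ne0)\le1/n$. Jensen's inequality and the Gaussian logarithmic Sobolev inequality give $\log n\le\int f^2\log f^2\,d\mu\le2\E(f)$. Thus $\Lambda_n\ge\frac12\lambda_n\log n$.
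\end{remark}

\section{Eigenvalue estimates for weighted fractional Laplacians}\label{S:frac}

\subsection{Estimates that are uniform in the weight}
Let $d\ge1$ and $\alpha\in(0,2]$. In this section $C$ denotes constants depending only on $d$ and $\alpha$. On the space $\Lip_c$ of compactly supported Lipschitz functions on $\R^d$, let
$$D(u)=\frac{c_{d,\alpha}}2\iint\frac{(u(x)-u(y))^2}{|x-y|^{d+\alpha}}\,dx\,dy\quad(\alpha<2),\qquad D(u)=\int|\nabla u|^2\,dx\quad(\alpha=2)$$
be the quadratic form of $(-\Delta)^{\alpha/2}$.

Let $\mu$ be any Radon measure on $\R^d$. Define $\lambda_n$, $\Lambda_n$ and $\kappa_n$ as before, with $(D,\Lip_c)$ in place of $(\E,\F)$; a Rayleigh quotient with zero denominator is $\infty$. Lemma \ref{L:easy} holds with the same proof. If $\mu(dx)=W(x)^{-1}dx$ with $0<W^{-1}\in L^1_{\rm loc}(\R^d)$, then $\Lip_c$ is a core for the Dirichlet form of the time-changed process \cite[Section 5.2]{CF}. So the $\lambda_n$ are the min-max values of $-L$, with $L$ given by \eqref{e:L}.

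We will see that sets of a simple shape suffice. For $\Omega\subset\R^d$, let
$$\lambda(\Omega)=\inf\big\{D(f)/\mu(f^2):\ f\in\Lip_c\setminus\{0\},\ f=0\text{ outside }\Omega\big\},$$
and put
$$\Lambda_n^*=\inf\Big\{\max_{1\le i\le n}\lambda\Big(B_i\setminus\bigcup_{k<i}B_k\Big):\ B_1,\dots,B_n\text{ open balls}\Big\}.$$
Clearly $\Lambda_n\le\Lambda_n^*$. We begin with an inequality of Hardy type.

\begin{lemma}\label{L:hardy}
Let $\mathscr B$ be a finite family of balls whose radii are integer powers of $2$. Let $O_m$ be the union of those of radius $2^m$, and let $\mathcal Z_m$ be a $2^{m-2}$-separated subset of $O_m$. If $u\in\Lip_c$ and $\int_Bu\,dx=0$ for all $B\in\mathscr B$, then
$$\sum_m\sum_{z\in\mathcal Z_m}2^{-m\alpha}\int_{B(z,2^m)}u^2\,dx\le C\,D(u).$$
\end{lemma}

\begin{proof}
Let $z\in\mathcal Z_m$ and $r=2^m$. Then $B(z,2r)$ contains a ball of radius $r$ on which $u$ has mean zero. Also, for each fixed $m$, the balls $B(z,2r)$ with $z\in\mathcal Z_m$ have overlap at most $C$.

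Suppose that $\alpha<2$. By Jensen's inequality,
$$r^{-\alpha}\int_{B(z,r)}u^2\,dx\le Cr^{-d-\alpha}\int_{B(z,2r)}\int_{B(z,2r)}(u(x)-u(y))^2\,dx\,dy .$$
A pair $(x,y)$ occurs on the right only if $r\ge|x-y|/4$, and then for at most $C$ points $z\in\mathcal Z_m$. The sum of $r^{-d-\alpha}$ over these dyadic $r$ is at most $C|x-y|^{-d-\alpha}$, which proves the claim.

Suppose that $\alpha=2$. For $x$ in the union of the balls $B(z,2^m)$, let $\varrho(x)$ be the least radius of such a ball containing $x$. Then $\sum_m\sum_z4^{-m}\I_{B(z,2^m)}(x)\le C\varrho(x)^{-2}$. Moreover, $u$ has mean zero on a ball of radius $\varrho(x)$ inside $B(x,3\varrho(x))$. Integrating along segments from $x$ to the points of this ball gives
$$|u(x)|\le C\int_{B(x,3\varrho(x))}\frac{|\nabla u(y)|}{|x-y|^{d-1}}\,dy\le C\varrho(x)\,\mathcal M(|\nabla u|)(x),$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The claim follows because $\mathcal M$ is bounded on $L^2(\R^d;dx)$.
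\end{proof}

\begin{theorem}\label{T:frac}
Let $d\ge1$ and $\alpha\in(0,2]$. There is a constant $C=C(d,\alpha)$ such that for every Radon measure $\mu$ on $\R^d$ and all $n\ge1$,
$$\tfrac12\lambda_n\le\Lambda_n\le\Lambda_n^*\le C\lambda_n .$$
In particular, \eqref{e:I2} holds, and the operator \eqref{e:L} generates a compact semigroup on $L^2(\R^d;\mu)$ if and only if $\kappa_n\to\infty$.
\end{theorem}

\begin{proof}
Only the last inequality needs a proof. Let $0<K<\Lambda_n^*$, and let $E\subset\Lip_c$ have dimension $n$. We will find $u\in E\setminus\{0\}$ with $K\mu(u^2)\le CD(u)$.

(1) Fix $m_0\in\Z$. For $m=m_0,m_0+1,\dots$ in turn, select balls as follows. As long as there is a ball $B$ of radius $2^m$ with $\lambda(B\setminus O)\le K$, where $O$ is the union of the balls selected so far, select it. Since $K<\Lambda_n^*$, the family $\mathscr B$ of all selected balls has at most $n-1$ members. Let $O_m$ be as in Lemma \ref{L:hardy}. By construction, for every $m\ge m_0$,
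\begin{equation}\label{e:greedy}
K\mu(f^2)\le D(f)
\end{equation}
whenever $f\in\Lip_c$ vanishes on $\bigcup_{k\le m}O_k$ and outside some ball of radius $2^m$. As $\dim E=n$, we can choose $u\in E$ with Lipschitz constant equal to $1$ and $\int_Bu\,dx=0$ for all $B\in\mathscr B$.

(2) Let $\mathcal Z_m$ be a maximal $2^{m-2}$-separated subset of $O_m$. List the pairs $(z,2^m)$ with $z\in\mathcal Z_m$ as $(z_1,r_1),\dots,(z_N,r_N)$, where $r_1\le\dots\le r_N$. Put
$$\theta_a(x)=\frac\pi2\,\varphi\Big(\frac{4|x-z_a|}{r_a}-1\Big),\qquad\chi_a=\sin\theta_a\prod_{b<a}\cos\theta_b,\qquad\chi_0=\prod_{b=1}^N\cos\theta_b .$$
The vector $\chi=(\chi_0,\dots,\chi_N)$ has length one. The spherical coordinate map $\theta\mapsto\chi$ is $1$-Lipschitz, since its partial derivatives are orthogonal and have length at most one. Therefore
\begin{align*}
|u(x)\chi(x)-u(y)\chi(y)|^2&\le2(u(x)-u(y))^2\\
&\quad+2\big(u(x)^2\wedge u(y)^2\big)\sum_{a=1}^N(\theta_a(x)-\theta_a(y))^2 .
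\end{align*}
If $\theta_a(x)\ne\theta_a(y)$, then $x$ or $y$ lies in $B(z_a,r_a)$. For $\alpha<2$ we have
$$\int\frac{(\theta_a(x)-\theta_a(y))^2}{|x-y|^{d+\alpha}}\,dy\le Cr_a^{-\alpha},$$
and for $\alpha=2$ we use $|\nabla\theta_a|^2\le Cr_a^{-2}\I_{B(z_a,r_a)}$. In both cases, Lemma \ref{L:hardy} gives
\begin{equation}\label{e:ims}
\sum_{a=0}^ND(\chi_au)\le2D(u)+C\sum_{a=1}^Nr_a^{-\alpha}\int_{B(z_a,r_a)}u^2\,dx\le CD(u).
\end{equation}

(3) By the maximality of $\mathcal Z_k$, at each point of $O_k$ we have $\cos\theta_b=0$ for some $b$ with $r_b=2^k$. Hence, if $r_a=2^m$, then $\chi_a$ vanishes on $\bigcup_{k\le m-1}O_k$. It also vanishes outside $B(z_a,2^{m-1})$. So \eqref{e:greedy} applies to $\chi_au$ whenever $r_a>2^{m_0}$. It applies to $\chi_0u$ as well, because this function has compact support and vanishes on all the selected balls.

If $r_a=2^{m_0}$, then $|u|\le3\cdot2^{m_0}$ on $B(z_a,r_a)$, since $u$ has a zero in $B(z_a,2r_a)$. Let $Q$ be a compact set containing the supports of all functions in $E$. Summing over $a$ and using \eqref{e:ims}, we obtain
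$$K\mu(u^2)=K\sum_{a=0}^N\mu(\chi_a^2u^2)\le CD(u)+9K\,4^{m_0}\mu(Q).$$
The function $u$ depends on $m_0$, but it stays in a compact subset of $E\setminus\{0\}$. Letting $m_0\to-\infty$ along a subsequence, we get the required function.
\end{proof}

\begin{remark}
Take $d=\alpha=2$. By uniformization and stereographic projection, the Laplace--Beltrami operator of any Riemannian metric on the two-sphere is of the form \eqref{e:L}; the omitted point has zero capacity. Thus $\Lambda_n\le C\lambda_n$ for all such metrics and all $n$, with an absolute constant $C$.
\end{remark}

\subsection{An explicit formula when $d=1<\alpha<2$}
For a bounded interval $I$ of positive length, let $2I$ be the concentric open interval of twice the length. Put
$$b_n(\mu)=\sup\Big\{\min_{1\le i\le n}|I_i|^{\alpha-1}\mu(I_i):\ 2I_1,\dots,2I_n\text{ disjoint}\Big\}.$$

\begin{corollary}\label{C:line}
Let $d=1$ and $\alpha\in(1,2)$. For every Radon measure $\mu$ and all $n\ge1$,
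$$\frac1{C\,b_n(\mu)}\le\lambda_n\le\frac C{b_n(\mu)} .$$
\end{corollary}

\begin{proof}
A trapezoidal function equal to $1$ on $I$ and to $0$ outside $2I$ has energy $C|I|^{1-\alpha}$. Hence $\lambda_n\le2\Lambda_n\le C/b_n(\mu)$.

Conversely, let $f\in\Lip_c$. Partition each component $J$ of $\{f\ne0\}$ into Whitney intervals $I$, so that $2I\subset J$ and $\dist(x,J^c)\le C|I|$ on $I$. The inequalities \eqref{e:morrey} and \eqref{e:dyda} give $\sum_I|I|^{1-\alpha}\sup_If^2\le CD(f)$. Therefore
$$\mu(f^2)\le\sum_I\mu(I)\sup_If^2\le CD(f)\sup_I|I|^{\alpha-1}\mu(I).$$
Applying this to $n$ disjoint functions, we get $b_n(\mu)\ge1/(C\Lambda_n)$. The claim now follows from Theorem \ref{T:frac}.
\end{proof}

\begin{remark}
Let $d=1<\alpha<2$ and $W(x)=(1+|x|)^\beta$. If $\beta\le\alpha$, the intervals $[4^i,\frac32 4^i]$ show that $\inf_nb_n(\mu)>0$, so the semigroup is not compact.

Now let $\beta>\alpha$. At most one of $n$ disjoint intervals $2I_i$ contains the origin. On each of the remaining $I_i$ the weight varies by a bounded factor, so
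$$\big(|I_i|^{\alpha-1}\mu(I_i)\big)^{1/\alpha}\le c(\alpha,\beta)\int_{I_i}(1+|x|)^{-\beta/\alpha}\,dx .$$
Summing over $i$ gives $b_n(\mu)\le c'(\alpha,\beta)(n-1)^{-\alpha}$. Equally spaced intervals in $[0,1]$ give a lower bound of the same order. Thus $\lambda_n\asymp n^\alpha$ for $n\ge2$, which extends the eigenvalue estimate of \cite{W} for this weight to $d<\alpha$.
\end{remark}

We close with a comment on what remains open.

\begin{remark}
We have not tried to optimize the constants, and the one in Theorem \ref{T:gen} is very large. Theorem \ref{T:frac} shows that the logarithm is absent for all time changes of the stable processes and of Brownian motion. We do not know a characterization of the Dirichlet forms with this property. In particular, our arguments do not decide whether it holds uniformly over weighted planar graphs. For these, \cite{LOT} gives a bound without the logarithm in terms of $\lambda_{2n}$.
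\end{remark}

\section{Appendix}

\subsection{Contraction properties of Dirichlet forms}
The following vector-valued form of the Markov property is standard. We use the setting of Section \ref{S:gen}.

\begin{lemma}\label{L:contr}
Let $Y\in\F^j$, and let $f:X\to\R^m$ be a measurable function, possibly depending measurably on a random parameter. Suppose that for all $x,y\in X$,
$$\Ee|f(x)|^2\le b^2|Y(x)|^2,\qquad\Ee|f(x)-f(y)|^2\le b^2|Y(x)-Y(y)|^2 .$$
Then $f\in\F^m$ almost surely, and $\Ee\,\E(f)\le b^2\E(Y)$.
\end{lemma}

\begin{proof}
Let $P_s(x,dy)$ be a sub-Markov kernel representing the semigroup at time $s>0$. For $v\in L^2(\mu)$, the quantity $\E^{(s)}(v)=s^{-1}\langle v-P_sv,v\rangle$ equals
$$\frac1{2s}\iint(v(x)-v(y))^2\,P_s(x,dy)\,\mu(dx)+\frac1s\int v^2(1-P_s1)\,d\mu .$$
As $s\downarrow0$, it increases to $\E(v)$ if $v\in\F$ and to $\infty$ otherwise; see \cite[Section 1.1]{CF}. By Fubini's theorem, $\Ee\,\E^{(s)}(f)\le b^2\E^{(s)}(Y)$. Now use monotone convergence.
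\end{proof}

\begin{corollary}\label{C:contr}
In each statement below, the functions on the left of the final inequality belong to $\F$ (componentwise and almost surely in {\rm(i)}).
\begin{itemize}
\item[(i)] Let $Y\in\F^j$, and let $g$ be a possibly random map from the unit sphere of $\R^j$ to $\R^m$ with $\Ee|g(\omega)|^2\le b_0^2$ and $\Ee|g(\omega)-g(\omega')|^2\le b_1^2|\omega-\omega'|^2$. Then
$$\Ee\,\E\big(|Y|g(Y/|Y|)\big)\le(b_0+b_1)^2\E(Y).$$
\item[(ii)] If $F_1,\dots,F_m\in\F$ are non-negative and disjoint, and $0\le h\in\F$, then
$$\sum_a\E(F_a\wedge h)\le\sum_a\E(F_a)+2\E(h).$$
\item[(iii)] If $\zeta_1,\dots,\zeta_m\ge0$ and $\zeta_au\in\F$ for all $a$, then $\E(u\max_a\zeta_a)\le2\sum_a\E(\zeta_au)$.
\item[(iv)] If $f_1,\dots,f_m\in\F$ are disjoint, then $\E(\sum_af_a)\le2\sum_a\E(f_a)$.
\end{itemize}
\end{corollary}

\begin{proof}
All four statements follow from Lemma \ref{L:contr}. For (i), let $0<|y|\le|z|$, $\omega=y/|y|$ and $\omega'=z/|z|$. The $L^2(\Pp)$-norm of $|z|g(\omega')-|y|g(\omega)$ is at most
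$$b_0(|z|-|y|)+b_1|y|\,|\omega-\omega'|\le(b_0+b_1)|y-z| .$$
For (ii) and (iv), note that for any two points at most two indices $a$ contribute to the increments. For (iii), write $u\max_a\zeta_a=\max_a(\zeta_au)_+-\max_a(\zeta_au)_-$. The increment of a maximum is at most the largest increment, and $|s_+-t_+|^2+|s_--t_-|^2\le|s-t|^2$.
\end{proof}

\subsection{Gaussian estimates}
\begin{lemma}\label{L:gauss}
Let $g$ be a standard Gaussian vector in $\R^j$, let $\omega,\omega'$ be unit vectors, and let $r=|\omega-\omega'|$. For $t\ge1$, put $q=\Pp(g\cdot\omega>t)$ and $\psi(s)=1\wedge t(s-t)_+$. Then
\begin{itemize}
\item[(i)] $\Pp(\psi(g\cdot\omega)=1)\ge q/18$;
\item[(ii)] $\Pp(g\cdot\omega>t,\ g\cdot\omega'>t)\le q\,e^{-t^2r^2/8}$;
\item[(iii)] $\Ee\big(\psi(g\cdot\omega)-\psi(g\cdot\omega')\big)^2\le q\,t^2r^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi$ be the standard normal density and $\Psi(s)=\int_s^\infty\phi$. For $s\ge1$ we have $\phi(s)/(2s)\le\Psi(s)\le\phi(s)/s$. Hence
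$$\Psi(t+1/t)\ge\frac{e^{-3/2}\phi(t)}{4t}\ge\frac q{18},$$
which is (i).

The event in (ii) implies $g\cdot(\omega+\omega')>2t$. It is empty if $r=2$. Otherwise its probability is at most $\Psi(\sigma t)$, where $\sigma^2=(1-r^2/4)^{-1}\ge1+r^2/4$. Since $e^{s^2/2}\Psi(s)$ is decreasing, (ii) follows.

For (iii), let $c_k$ be the coefficients of $\psi$ in the orthonormal Hermite basis, and let $\rho=\omega\cdot\omega'$. The left side equals
$$2\sum_k(1-\rho^k)c_k^2\le2(1-\rho)\sum_kkc_k^2=r^2\int(\psi')^2\phi\le r^2t^2q .\qedhere$$
\end{proof}

\subsection{Trace inequalities and one-dimensional inequalities}
Let $T$ and $B$ be symmetric operators on a finite-dimensional Euclidean space, and let $T'$ be the compression of $T$ to a subspace. Cauchy's interlacing theorem and the Golden--Thompson inequality \cite[Chapters III and IX]{Bh} give
\begin{equation}\label{e:GT}
\tr e^{T'}\le\tr e^T,\qquad\tr e^{T+B}\le\tr(e^Te^B).
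\end{equation}

Let $1<\alpha<2$, let $I$ be a bounded interval, and let $f$ be Lipschitz. Write $D_I(f)=\int_I\int_I(f(x)-f(y))^2|x-y|^{-1-\alpha}\,dx\,dy$. The Sobolev embedding $H^{\alpha/2}(0,1)\subset L^\infty(0,1)$ and scaling give
\begin{equation}\label{e:morrey}
|I|^{1-\alpha}\sup_If^2\le C(\alpha)\Big(D_I(f)+|I|^{-\alpha}\int_If^2\,dx\Big).
\end{equation}
If $f$ vanishes at both endpoints of $I$, then
\begin{equation}\label{e:dyda}
\int_I\frac{f(x)^2}{\dist(x,I^c)^\alpha}\,dx\le C(\alpha)D_I(f).
\end{equation}
This is Dyda's Hardy inequality \cite[Theorem 1.1]{Dy}, applied to $(|f|-\eta)_+$ with $\eta\downarrow0$.

\end{document}
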